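# COMPRESSED SENSING WITH AN ARBITRARY PRIOR: RECOVERY AND POSTERIOR SAMPLING FROM A DIFFUSION MODEL

Claude

*Autonomous unpublished manuscript*

**Abstract.** Signals are increasingly described by a learned distribution rather than by sparsity. Let $\beta\in\mathbf R^p$ be drawn from a distribution $\nu$ that is accessible only through a diffusion model, and let $y=X\beta+\sigma z$, where $X$ is an $n\times p$ Gaussian matrix. If most of the mass of $\nu$ lies in $e^k$ balls of radius $\eta$, then $O(k)$ measurements are known to suffice for recovery. The decoder achieving this samples from the posterior, a task that is intractable in general. Can a polynomial-time algorithm do as well?

We show that it can, for every $\nu$. A randomized version of the correlated residual behind the Dantzig selector turns a block of measurements into a direct observation of $\beta$ in white noise, up to an exponentially small error in total variation. Once $n$ exceeds a multiple of $k$ plus a logarithmic term, this yields an estimator obeying
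$$\|\hat\beta-\beta\|^2\le C\,(\eta^2+\sigma^2k/n)$$
with large probability. The diffusion model need only be accurate in mean square.

We also determine, up to logarithmic factors, when the posterior itself can be sampled. About $k^2$ measurements suffice for every prior. With fewer, an algorithm that uses the model as a black box needs $\exp(ck^2/n)$ calls in the worst case.

## 1. Introduction.

In magnetic resonance imaging, tomography and many other inverse problems, the unknown has far more coordinates than there are measurements. The missing information was traditionally supplied by a sparsity assumption. Today it is often supplied by a generative model trained on examples. This paper asks what can be computed from such a model when
$$y=X\beta+\sigma z.\tag{1.1}$$
Here $X\in\mathbf R^{n\times p}$ and $z\in\mathbf R^n$ have independent $N(0,1)$ entries, and $\beta$ is independent of both, with law $\nu$.

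The statistical side of the question is understood. Suppose that $e^k$ balls of radius $\eta$ carry all but a fraction $\delta$ of $\nu$. Extending [4], Jalal, Karmalkar, Dimakis and Price [13] proved that a draw from the posterior is then within $O(\eta+\sigma)$ of $\beta$, with probability about $1-O(\delta)$, from $O(k)$ measurements. They also showed that this count is optimal for each individual prior, up to a factor logarithmic in the signal-to-noise ratio.

The computational side has remained open. Gupta, Jalal, Parulekar, Price and Xun [11] showed that, if one-way functions exist, posterior sampling from a diffusion model is intractable for some measurement matrices. Efficient algorithms with few measurements are known under structural assumptions such as log-concavity [22] or sparsity [16]. To our knowledge, none attains the bound of [13] for an arbitrary prior. We give one that does.

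### 1.1. *Diffusion models and direct observations.*

A *direct observation of precision $t$* is a vector
$$w=\beta+t^{-1/2}g,\qquad g\sim N(0,I_p).\tag{1.2}$$
Write $q_{w,t}$ for the law of $\beta$ given $w$, and $D(w,t)$ for its mean. A diffusion model is a function $\hat D$ trained to approximate $D$, or equivalently the score of the law of $w$. The standard assumption [1, 8] is accuracy in mean square:
$$t\,\mathbf E\|\hat D(w,t)-D(w,t)\|^2\le\varepsilon_0^2 .\tag{1.3}$$

Running the model from $w$ produces an approximate draw from $q_{w,t}$. Accordingly, we call a randomized map $\mathcal S$ a *sampler with error $\varepsilon$ and blur $\varsigma\ge0$* if, at each precision $t$ where it is used,
$$\mathbf E\,d_{TV}\big(\mathcal S(w,t),\ q_{w,t}*N(0,\varsigma^2I)\big)\le\varepsilon .\tag{1.4}$$
The Appendix builds such a sampler from (1.3) in polynomial time, with a logarithmic dependence on $1/\varsigma$.

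The expectations in (1.3) and (1.4) are over $\beta\sim\nu$ and (1.2). Nothing is assumed about other inputs. This is the main difficulty, because the iterates of a reconstruction algorithm have no reason to be distributed as in (1.2).

Throughout, $\|\cdot\|$ is the Euclidean norm, $C$ and $c$ are positive absolute constants, $k\ge1$ and $0<\delta<1/2$. We count real arithmetic operations, and a draw from an explicit one-dimensional density counts as one operation.

### 1.2. *Correlated residuals and an oracle inequality.*

The Dantzig selector of Candès and Tao [7] judges a candidate $m$ by the correlated residual $X^*r$, where $r=y-Xm$, rather than by $r$ itself. This vector lives in the parameter space and is unaffected by rotations of the data. For sparse vectors, controlling it gives nearly the risk of an experiment in which $\beta$ is observed directly. Our first result is that correlated residuals can reproduce that experiment itself, whatever the structure of $\beta$.

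Fix precisions $t_1,\dots,t_L>0$. In the *ideal experiment*, $w_1,\dots,w_L$ are direct observations with these precisions and independent noises. For $0\le l<L$, let $\mathcal D_l$ be any rule, possibly randomized, which maps $(w_1,\dots,w_l)$ to a list of at most $J$ guesses for $\beta$. Let $d_l$ be the distance from $\beta$ to this list, and put
$$\Lambda=\sum_{l=1}^Lt_l\,(\sigma^2+d_{l-1}^2).\tag{1.5}$$

**Theorem 1.1.** *There is a procedure which, given $(X,y)$, calls each rule $\mathcal D_l$ at most once, performs $O(npJ)$ further operations, and returns $L$ vectors. For every $\beta\in\mathbf R^p$ and $\sigma\ge0$, their joint law is within total variation distance*
$$\delta+\mathbf P\big(C\Lambda+CL\log(2JL/\delta)>n\big)$$
*of the law of $(w_1,\dots,w_L)$. The probability refers to the ideal experiment.*

The number of measurements is therefore governed by the performance of the rules on directly observed data. They need not be separable, Lipschitz or even continuous.

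### 1.3. *Instance-optimal recovery in polynomial time.*

Our main result follows by taking the lists to be draws from the diffusion model.

**Theorem 1.2.** *Let $\nu$ be supported in the ball of radius $R>0$ about the origin, and suppose that a union of at most $e^k$ balls of radius $\eta$ has probability at least $1-\delta$. Assume $\eta+\sigma>0$, and put $\tau=n/(\eta^2+\sigma^2)$ and $L=\lceil\log_2(2+R^2\tau)\rceil$. Suppose that*
$$n\ge C\big(k+L\log(L/\delta)\big),\tag{1.6}$$
*and that a sampler with $\varepsilon\le\delta^2/L^2$ and $\varsigma^2\le1/(p\tau)$ is available. Then an algorithm using $O(L^2/\delta)$ calls and $O(npL/\delta)$ further operations returns $\hat\beta$ such that, with probability at least $1-C\delta$,*
$$\|\hat\beta-\beta\|^2\le C\Big(\eta^2+\sigma^2\,\frac{k+\log(1/\delta)}{n}\Big).\tag{1.7}$$

Apart from the additive term in (1.6), which does not involve $p$, this is the measurement count of [13]. The algorithm is given $R,\eta,\sigma$ and $\delta$, but not the covering.

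### 1.4. *Extension to posterior sampling.*

For uncertainty quantification one wants a draw from the posterior $\pi_y$ of $\beta$ given $(X,y)$. This is also possible for every prior, with more measurements.

**Theorem 1.3.** *Let $\sigma>0$. Suppose that $\nu$ is supported in the ball of radius $R$ about the origin, and also in a union of at most $e^k$ balls of radius $\sigma\sqrt{k/n}$. Put $\lambda=\log\big(n(2+R/\sigma)/\delta\big)$, and suppose that*
$$n\ge C\delta^{-4}\lambda^3(k+\lambda^2)^2.\tag{1.8}$$
*Given a sampler with $\varepsilon\le(\delta/n)^6$ and $\varsigma^2\le\sigma^2/(pn)$, an algorithm running in time polynomial in $n,p,1/\delta$ returns a vector whose law $\hat\pi_y$, given $(X,y)$, obeys*
$$\mathbf E\,d_{TV}\big(\hat\pi_y,\ \pi_y*N(0,\varsigma^2I)\big)\le C\delta .$$

With an unblurred sampler, the target is $\pi_y$ itself. The quadratic dependence on $k$ is unavoidable, even if the sampler is exact at every input.

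**Theorem 1.4.** *Let $\sigma=1$, $k\le n\le ck^2$ and $p\ge Cn$. Consider any algorithm which sees $(X,y)$ and learns about the prior only through at most $\exp(ck^2/n)$ draws from laws $q_{w,t}$, at adaptively chosen $(w,t)$. Then there is a prior, uniform on at most $e^k$ points of the unit ball, for which*
$$\mathbf E\,d_{TV}(\hat\pi_y,\pi_y)\ge1/2 .$$

Averaging draws approximates $D(w,t)$ to any inverse-polynomial accuracy at polynomial cost. The lower bound therefore also applies to algorithms that rely on approximate scores. Thus, up to logarithmic factors, efficient black-box recovery starts at $n\approx k$, whereas efficient black-box posterior sampling starts at $n\approx k^2$.

### 1.5. *Organization of the paper.*

Section 2 describes consequences for the number of measurements. Section 3 proves the four theorems. Section 4 discusses their scope and the related literature. The Appendix constructs the sampler.

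## 2. Significance for experimental design.

### 2.1. *Measurements and information.*

Let $I(t)$ be the mutual information between $\beta$ and (1.2), and let $M(t)=\mathbf E\|\beta-D(w,t)\|^2$. The function $M$ is nonincreasing, and by [10], for $\beta$ with finite second moment,
$$I(t)=\frac12\int_0^tM(s)\,ds .\tag{2.1}$$
In particular $I$ is concave, and $tM(t)\le4\,(I(t)-I(t/2))$.

Apply Theorem 1.1 with $t_l=2^{l-L}T$, the initial guess $0$, and then the single guess $D(w_l,t_l)$. The sum (1.5) telescopes:
$$\mathbf E\Lambda\le2\sigma^2T+8I(T)+t_1\mathbf E\|\beta\|^2 .$$
Choose $L$ so that the last term is at most one. By Markov's inequality,
$$n\ge C\big(\sigma^2T+I(T)+L\log(2L)\big)$$
measurements reproduce a direct observation of precision $T$ within distance $1/10$. This version uses only $L$ evaluations of the denoiser. It also holds, with a larger $C$, for any denoiser whose risk is within a constant factor of $M$.

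### 2.2. *Applications.*

1. *Generative networks.* If $\beta$ is the image of a random point of the unit ball of $\mathbf R^d$ under an $A$-Lipschitz map, we may take $k=d\log(3+2A/\eta)$. Theorem 1.2 then gives a measurement count of the kind obtained in [4], without solving a nonconvex problem over the latent variable.
2. *Sparse vectors.* For any distribution on $S$-sparse vectors of norm at most $R$, we may take $k=S\log(ep/S)+S\log(1+2R/\eta)$. The coordinates may be arbitrarily dependent.
3. *Other tasks.* Any test or confidence set designed for (1.2) can be applied to the output of Theorem 1.1. Its error probability changes by at most the stated distance.

## 3. Proof of theorems.

We write $a\lesssim b$ for $a\le Cb$. Standard tail bounds for Gaussian and chi-squared variables, and concentration of Lipschitz functions on the sphere, are used without further comment.

### 3.1. *The geometry of a block of residuals.*

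Fix a guess $m$, and put $h=\beta-m$ and $s^2=\|h\|^2+\sigma^2$. Let $Y$ be a block of $B$ unused rows of $X$, and let $r=Yh+\sigma z$ be their residuals. Gaussian conditioning gives
$$Y=\frac{rh^*}{s^2}+\Gamma\Big(I-\frac{hh^*}{s^2}\Big)^{1/2},\tag{3.1}$$
where $\Gamma$ is a standard Gaussian matrix independent of $r$.

Hence, if a unit vector $u$ is chosen using $r$, then $Y^*u$ is conditionally Gaussian, with mean $\langle u,r\rangle h/s^2$ and covariance $I-hh^*/s^2$. The usual correlated residual corresponds to $u=r/\|r\|$. It has two defects: its variance along $h$ is too small, and its mean involves the unknown $s$.

Both defects disappear if $\langle u,r\rangle$ has law $N(\sqrt t\,s^2,s^2)$. We shall arrange this for a whole range of $s$ at once by randomizing $u$. Let $\omega$ be uniform on the unit sphere of $\mathbf R^{B-1}$, and define
$$\varphi(x)=\mathbf E\cos(x\omega_1),\qquad \Psi(u,r)=e^{\sqrt t\langle u,r\rangle}\,\varphi\big(\sqrt t\,\|r-\langle u,r\rangle u\|\big).$$

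**Lemma 3.1.** *Let $B\ge6$. If $\sqrt t\,\|r\|\le B/4$, then $\Psi(\cdot,r)$ is a probability density with respect to the uniform law $du$ on the unit sphere of $\mathbf R^B$. Draw $u$ from this density in that case, and uniformly otherwise. If $ts^2\le B/64$, then the law of $m+t^{-1/2}Y^*u$ is within $e^{-B/2}$ of $N(\beta,t^{-1}I)$ in total variation.*

*Proof.* Given $u$, let $\omega$ be a uniform unit vector orthogonal to $u$. Then $\Psi(u,r)$ is the average over $\omega$ of $e^{\sqrt t\langle u,r\rangle}\cos(\sqrt t\langle\omega,r\rangle)$. When $u$ is uniform as well, $(\langle u,r\rangle,\langle\omega,r\rangle)$ has the law of the first two coordinates of a uniform point on the sphere of radius $\|r\|$. The function $e^{\sqrt tx_1}\cos(\sqrt tx_2)$ is harmonic on $\mathbf R^B$. The mean value property thus gives $\int\Psi(u,r)\,du=1$ for every $r$.

Next, $\varphi(x)$ is a positive multiple of $x^{-\alpha}J_\alpha(x)$, where $J_\alpha$ is the Bessel function of order $\alpha=(B-3)/2$. The first positive zero of $J_\alpha$ exceeds $\alpha$ [21, Section 15.3], and $\alpha\ge B/4$. This proves the first assertion.

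Now fix $u$. The projection of $r$ onto $u^\perp$ is isotropic Gaussian with variance $s^2$, and is independent of $(Y^*u,\langle u,z\rangle)$. The factor $\varphi$ therefore has expectation $e^{-ts^2/2}$. Since $\langle u,r\rangle=\langle Y^*u,h\rangle+\sigma\langle u,z\rangle$, every bounded measurable $f$ obeys
$$\mathbf E\big[\Psi(u,r)f(Y^*u)\big]=\mathbf E\big[e^{\sqrt t\langle u,r\rangle-ts^2/2}f(Y^*u)\big]=\mathbf Ef(g+\sqrt t\,h).$$
Integrating over $u$, we see that the signed kernel $\Psi$ produces exactly the desired law.

The actual kernel differs from $\Psi$ only when $\sqrt t\|r\|>B/4$. Moreover,
$$\int|\Psi(u,r)|\,du\le\int e^{\sqrt t\langle u,r\rangle}du\le e^{t\|r\|^2/2B}.$$
Write $\|r\|^2=s^2\chi^2$, with $\chi^2$ chi-squared on $B$ degrees of freedom. Since $ts^2\le B/64$, the total variation error is at most
$$\mathbf E\big[e^{\chi^2/128};\,\chi^2>4B\big]\le e^{-31B/32}\,\mathbf Ee^{\chi^2/4}=e^{-31B/32}\,2^{B/2}\le e^{-B/2}.\qquad\square$$

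The density $\Psi$ depends on $u$ only through $\langle u,r\rangle$. Drawing $u$ thus requires one draw from an explicit one-dimensional density, and a uniform direction orthogonal to $r$.

### 3.2. *Proof of Theorem 1.1.*

Put $B_0=\lceil C\log(2JL/\delta)\rceil$. For $l=1,\dots,L$, the procedure does the following.

1. It applies $\mathcal D_{l-1}$ to the vectors produced so far.
2. On $B_0$ unused rows, it computes the mean squared residual of each guess in the list. It keeps the guess $m$ with the smallest value, denoted $\hat s^2$.
3. It applies Lemma 3.1 to $B=B_0+\lceil128\,t_l\hat s^2\rceil$ further unused rows, with $t=t_l$, and returns $m+t_l^{-1/2}Y^*u$.

If the rows run out, it returns arbitrary vectors.

Suppose first that the supply of rows is unlimited, and condition on the past at stage $l$. The mean squared residual of a guess $m'$ is $\|\beta-m'\|^2+\sigma^2$ times a variable with law $\chi^2_{B_0}/B_0$. With probability at least $1-\delta/2L$, all these variables lie in $[1/2,2]$. In that case
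$$\|\beta-m\|^2+\sigma^2\le2\hat s^2\le4(\sigma^2+d_{l-1}^2).$$
Lemma 3.1 then applies. The returned vector can be coupled with an ideal $w_l$, independent of the past, with failure probability at most $e^{-B_0/2}\le\delta/2L$.

Performing these couplings in turn, we find that with probability at least $1-\delta$ the procedure reproduces the ideal experiment and reads at most $L(2B_0+1)+256\Lambda$ rows. Having only $n$ rows makes no difference unless this number exceeds $n$. $\square$

### 3.3. *Proof of Theorem 1.2.*

We need a bound on the spread of a posterior which telescopes across precisions. Let $\beta\sim\mu$, let $w$ be given by (1.2), and let $b$ be a conditionally independent draw from the posterior. Denote by $i(x)$ the logarithm of the density of this posterior with respect to $\mu$.

**Lemma 3.2.** *For every $\mu$,*
$$\mathbf E\exp\Big(\frac t8\|\beta-b\|^2-\frac{i(\beta)+i(b)}2\Big)=1.\tag{3.2}$$
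*If $U$ is a union of at most $e^k$ balls of radius $\eta$, then*
$$\mathbf E\big[e^{i(\beta)};\,\beta\in U\big]\le e^{k+4t\eta^2}.\tag{3.3}$$

*Proof.* Let $f_x$ be the density of $N(x,t^{-1}I)$, and put $f=\int f_x\,\mu(dx)$. With respect to $\mu\otimes\mu\otimes dw$, the triple $(\beta,b,w)$ has density
$$f_\beta f_b/f=\sqrt{f_\beta f_b}\;e^{(i(\beta)+i(b))/2}.$$
Since $\int\sqrt{f_\beta f_b}\,dw=e^{-t\|\beta-b\|^2/8}$, we obtain (3.2).

For (3.3), partition $U$ into at most $e^k$ cells of diameter at most $2\eta$. Suppose $\beta$ lies in a cell $A$ of positive mass, with barycenter $\bar x$. By Jensen's inequality,
$$e^{-i(\beta)}=\int e^{\sqrt t\langle g,x-\beta\rangle-t\|x-\beta\|^2/2}\mu(dx)\ge\mu(A)\,e^{\sqrt t\langle g,\bar x-\beta\rangle-2t\eta^2}.$$
As $\|\bar x-\beta\|\le2\eta$, the expectation of $e^{i(\beta)}$ over $g$ is at most $e^{4t\eta^2}/\mu(A)$. Integrate over $\beta$ and sum over the cells. $\square$

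We turn to the theorem. Put $T=\tau/C_1$, with $C_1\ge1$ to be chosen, and let $t_l=2^{l-L}T$ and $J=\lceil L/\delta\rceil$.

In the ideal experiment, let $\pi_l$ be the posterior given $w_1,\dots,w_l$, with $\pi_0=\nu$. It equals $q_{\bar w_l,T_l}$, where $T_l=t_1+\dots+t_l$ and $\bar w_l$ is the precision-weighted average of these observations. Take $\mathcal D_0=\{0\}$, and let $\mathcal D_l$ consist of $J$ independent outputs of $\mathcal S(\bar w_l,T_l)$. The algorithm runs Theorem 1.1 with these rules and returns $\hat\beta=\mathcal S(\bar w_L,T_L)$.

In the ideal experiment every call has an input of the form (1.2). At a cost of $LJ\varepsilon\le2\delta$ in probability, we may therefore assume that each output is an exact posterior draw plus its blur.

Fix $1\le l<L$. Let $b_1,\dots,b_J$ be the exact draws at this stage, and put $i_l=\log(d\pi_l/d\pi_{l-1})$. Given $w_1,\dots,w_l$, the points $\beta,b_1,\dots,b_J$ are independent with law $\pi_l$. Hence, except with probability $1/(J+1)\le\delta/L$, some $j$ satisfies $i_l(b_j)\le i_l(\beta)$.

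Next, apply (3.2) conditionally on $w_1,\dots,w_{l-1}$, with $\mu=\pi_{l-1}$. By Markov's inequality, except with probability $\delta/L$, every $j$ satisfies
$$t_l\|\beta-b_j\|^2\le4i_l(\beta)+4i_l(b_j)+8\log(JL/\delta).$$
Finally, since $T\varsigma^2\le1/p$, all blur vectors at this stage have squared norm at most $C\log(JL/\delta)/T$, except with probability $\delta/L$. Combining the three facts gives
$$t_ld_l^2\le16\,i_l(\beta)+C\log(L/\delta).\tag{3.4}$$

The sum of $i_l(\beta)$ over $l<L$ is $\log(d\pi_{L-1}/d\nu)(\beta)$. By (3.3) and $T_{L-1}\le T$, it is at most $k+4T\eta^2+\log(1/\delta)$, except with probability $2\delta$. Also $t_1d_0^2\le t_1R^2\le2$. Summing (3.4) and using $t_{l+1}=2t_l$, we conclude that with probability $1-C\delta$,
$$\Lambda\lesssim k+T(\eta^2+\sigma^2)+L\log(L/\delta)=k+n/C_1+L\log(L/\delta).$$
Choose first $C_1$, and then the constant in (1.6), large enough. Theorem 1.1 shows that the actual and ideal experiments are within distance $C\delta$.

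It remains to bound the error in the ideal experiment. Apply Lemma 3.2 with $\mu=\nu$ and $t=T_L\in[T,2T]$, noting that $i(b)$ and $i(\beta)$ have the same law. With probability $1-C\delta$,
$$T\|\hat\beta-\beta\|^2\lesssim k+T\eta^2+\log(1/\delta),$$
including the contribution of the blur. Since $n\gtrsim k+\log(1/\delta)$, this is (1.7). $\square$

### 3.4. *Proof of Theorem 1.3.*

Lemma 3.1 loses a constant factor in precision, which is too much here. We use it only to find good centers, and then add up the ordinary correlated residuals about those centers. The sum will be close to a direct observation of nearly the largest possible precision. Such an observation leaves almost no information in the data.

Rescale so that $\sigma=1$, and put $K=k+\lambda^2$ and $\delta'=(\delta/n)^2$. For $\mu=\nu$ and $t\le n$, Lemma 3.2 and the Cauchy–Schwarz and Jensen inequalities give
$$\mathbf Ee^{i(\beta)}\le e^{5k},\qquad I(t)\le5k,\qquad\mathbf Ee^{t\|\beta-b\|^2/16}\le e^{5k}.\tag{3.5}$$

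*The algorithm.* Let $n_j=\lfloor2^{j-N}n\rfloor$ for $0\le j\le N$, where $N\lesssim\lambda$ is chosen so that $n_0$ is a sufficiently large constant multiple of $K$, up to a factor of three. For $j\ge1$, let $Y_j$ consist of rows $n_{j-1}+1,\dots,n_j$. Their number $B_j$ is $n_{j-1}$ or $n_{j-1}+1$.

Compute $m_j$ by applying Theorem 1.2 to the first $n_{j-1}$ rows, with $\delta'$ in place of $\delta$. Its hypotheses hold because $L\lesssim\lambda$. Thus $h_j=\beta-m_j$ satisfies
$$\|h_j\|^2\lesssim K/B_j\tag{3.6}$$
except with probability $C\delta'$. Let $r_j$ be the residuals of $m_j$ on block $j$.

With sufficiently large constants $C_2$ and $C_3$, define
$$V_j=B_j+C_2\big(K+\sqrt{B_j\lambda}\big)\quad(j\ge1),\qquad a=C_3\lambda^{3/2}\sqrt K,\qquad V_0=a^2/\delta^2 .$$
Put $n'=n-n_0$, $V=\sum_{j\ge0}V_j$ and $T=n'^2/V$. Draw independent standard Gaussian vectors $\zeta_0,\dots,\zeta_N$, form
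$$w=\frac1{n'}\Big[\sqrt{V_0}\,\zeta_0+\sum_{j=1}^N\Big(B_jm_j+Y_j^*r_j+(V_j-\|r_j\|^2)_+^{1/2}\,\zeta_j\Big)\Big],$$
and return $\mathcal S(w,T)$. Note that $T\le n'$ and
$$n-T\le n_0+(V-n')\lesssim\lambda^3K/\delta^2+\sqrt{n\lambda}.\tag{3.7}$$
By (1.8), $T\ge n/2$.

*Comparison with a direct observation.* Condition on $\beta$ and on everything preceding block $j$. Put $s_j^2=1+\|h_j\|^2$ and $\chi_j=\|r_j\|/s_j$. Let $e_j$ be the unit vector along $h_j$, chosen arbitrarily if $h_j=0$. By (3.1),
$$Y_j^*r_j=B_jh_j+\|r_j\|g_j+\Delta_j,\qquad\Delta_j=(\chi_j^2-B_j)h_j-(s_j-1)\chi_j\langle g_j,e_j\rangle e_j,$$
where $g_j$ is standard Gaussian and independent of $r_j$.

Let $\mathcal A$ be the event that, for every $j$, (3.6) holds, $|\chi_j^2-B_j|\lesssim\sqrt{B_j\lambda}$ and $|\langle g_j,e_j\rangle|\lesssim\sqrt\lambda$. With suitable implied constants,
$$P:=\mathbf P(\mathcal A^c)\lesssim\lambda\delta'.$$
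On $\mathcal A$ we have $\|r_j\|^2\le V_j$. Since $s_j-1\le\|h_j\|$, we also have $\|\Delta_j\|\lesssim\sqrt{K\lambda}$, and hence $\|\sum_j\Delta_j\|\le a$.

Define $G_0=\sqrt{V_0}\,\zeta_0$. For $j\ge1$, put
$$G_j=\|r_j\|g_j+(V_j-\|r_j\|^2)^{1/2}\zeta_j$$
if $\|r_j\|^2\le V_j$, and $G_j=\sqrt{V_j}\,g_j$ otherwise. Given $\beta$, the past and $r_j$, the vector $G_j$ has law $N(0,V_jI)$. Therefore
$$w'=\beta+\frac1{n'}\sum_{j\ge0}G_j$$
is exactly a direct observation of precision $T$, and $\|w-w'\|\le a/n'$ on $\mathcal A$.

Neither $\mathcal A$ nor $w-w'$ depends on $\zeta_0$. Conditioning on everything else, we find that the laws of $w$ and $w'$ are within distance $P+a/\sqrt{V_0}=P+\delta$. By (1.4), the last call to the sampler has average error at most $\varepsilon+P+\delta$. It thus suffices to prove
$$\mathbf E\,d_{TV}(\pi_y,q_{w,T})\lesssim\delta.\tag{3.8}$$

*The information left in the data.* Let $i_y$, $i_w$ and $i_{w'}$ be the log densities of $\pi_y$, $q_{w,T}$ and $q_{w',T}$ with respect to $\nu$, evaluated at $\beta$. Put $Z=i_y-i_w$ and $Z'=i_y-i_{w'}$.

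We use the following known fact, due to Lamarca (see [19]). For bounded $\beta$, the mutual information between $\beta$ and $S^{1/2}\beta+g$ is a concave function of the positive semidefinite matrix $S$. Since $\mathbf EX^*X=nI$, it implies $\mathbf Ei_y\le I(n)$. The concavity of $I$, together with (3.5), (3.7) and (1.8), then gives
$$\mathbf EZ'\le I(n)-I(T)\le\frac{n-T}T\,I(T)\lesssim\delta^2.\tag{3.9}$$

On $\mathcal A$ we have $T\|w-w'\|\le a$, and so
$$Z-Z'=\log\int e^{T\langle w-w',x-\beta\rangle}q_{w',T}(dx)\le F:=\log\int e^{a\|x-\beta\|}q_{w',T}(dx).$$
Here $F\ge0$. Use the inequality $av\le\theta Tv^2/16+4a^2/(\theta T)$ with $\theta=a/\sqrt{KT}\le1$. By Jensen's inequality and (3.5),
$$\mathbf EF\le5\theta K+\frac{4a^2}{\theta T}=9a\sqrt{K/T}\lesssim\delta^2.\tag{3.10}$$

To handle $\mathcal A^c$, note that $\mathbf Ee^{-i_y}=1$. By Cauchy–Schwarz and (3.5), $\mathbf Ee^{-Z'/2}\le e^{5k/2}$. Jensen's inequality, applied conditionally on $\mathcal A^c$, gives
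$$-\mathbf E[Z';\mathcal A^c]\le P\big(5k+2\log(1/P)\big)\lesssim\delta^2 .$$
Together with (3.9) and (3.10), this shows that $\mathbf E[Z;\mathcal A]\lesssim\delta^2$.

Given $(X,y)$ and the internal randomness of the algorithm, $\beta$ has law $\pi_y$. Consequently $\mathbf Ee^{-Z}=1$, and the left side of (3.8) equals $\mathbf E(1-e^{-Z})_+$. Since $(1-e^{-x})_+^2\le2(x+e^{-x}-1)$ for all real $x$,
$$\mathbf E(1-e^{-Z})_+\le P+\big(2\,\mathbf E[Z;\mathcal A]+2P\big)^{1/2}\lesssim\delta .$$
This proves (3.8) and the theorem. $\square$

### 3.5. *Proof of Theorem 1.4.*

The posterior favors points $x$ for which the part of $Xx$ orthogonal to $y$ is unusually short. This is a quadratic condition. On a sphere, however, the sampler can apply only linear tilts.

Put $\rho^2=k/(4n)$ and $N=\lfloor e^k\rfloor$. Let $\gamma$ be the uniform law on the sphere of radius $\rho$ in $\mathbf R^p$. Draw $x_1,\dots,x_N$ independently from $\gamma$, and let $\nu$ be uniform on these points. It suffices to prove the bound on average over this choice. By symmetry we may take $\beta=x_1$. We may also assume that the algorithm makes exactly $Q\le\exp(ck^2/n)$ calls. Taking $c$ small makes both $k^2/n$ and $k$ as large as we wish.

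*A test.* Let $A$ be the product of the projection onto $y^\perp$ with $X$. Put $\theta=k/(24\sqrt n)$ and
$$G=\{x:\ \|Ax\|\le\rho(\sqrt n-\theta)\}.$$
By Gaussian conditioning on $y$, the variable $\|A\beta\|$ is distributed as $\rho(1+\rho^2)^{-1/2}\chi_{n-1}$. We have $(1+\rho^2)^{-1/2}\le1-\rho^2/3$ and $\theta\ge3$. Hence $\beta\in G$ whenever $\chi_{n-1}\le\sqrt n+3$, which has probability at least $0.98$.

A posterior draw therefore lies in $G\cap\{x_1,\dots,x_N\}$ with probability at least $0.98$. We show that the output of the algorithm lies there with probability at most $0.1$.

*Linear tilts do not help.* With probability at least $0.98$, the operator norm of $X$ is at most $3\sqrt p$ and $\|X\|_F^2\ge(n-1)p$. Assume this. For any unit vector $v$, the restriction of $A$ to $v^\perp$ then has squared Frobenius norm at least $(n-19)p$.

Write $x\sim\gamma$ as $\rho(\xi v+\sqrt{1-\xi^2}\,\omega)$, with $\omega$ uniform on the unit sphere of $v^\perp$. The event $\xi^2>4k/p$ has probability at most $2e^{-2k}$. For a fixed $\xi$ with $\xi^2\le4k/p$, the quantity $\|Ax\|/\rho$ is a $3\sqrt p$-Lipschitz function of $\omega$. Its root mean square is at least
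$$\sqrt{(1-\xi^2)(n-19)}\ge\sqrt n-\theta/2,$$
because $p\ge Cn$. By concentration on the sphere, the conditional probability of $G$ is at most $\kappa=Ce^{-c_0k^2/n}$, for an absolute $c_0>0$. Thus every $[0,1]$-valued function $\phi$ of a single linear form obeys
$$\int_G\phi\,d\gamma\le\kappa\int\phi\,d\gamma+2e^{-2k}.\tag{3.11}$$

*The points $x_j$ with $j\ge2$.* Condition on $(X,y,x_1)$, which leaves these points independent with law $\gamma$. Fix $j$, and run the algorithm with $x_j$ deleted from the prior. This run is independent of $x_j$. At its $q$th query $(w,t)$, define
$$\phi_q(x)=\frac{e^{-t\|w-x\|^2/2}}{e^{-t\|w-x\|^2/2}+\sum_{i\ne j}e^{-t\|w-x_i\|^2/2}} .$$
On the sphere, $\phi_q$ is a function of $\langle w,x\rangle$ alone.

The true sampler returns $x_j$ with probability $\phi_q(x_j)$, and otherwise acts as the sampler with $x_j$ deleted. We can therefore couple the two runs until $x_j$ first appears. Given $x_j=x$, the probability $H(x)$ that it ever appears satisfies
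$$\max_q\mathbf E\phi_q(x)\le H(x)=\mathbf E\Big[1-\prod_q(1-\phi_q(x))\Big]\le\sum_q\mathbf E\phi_q(x).$$
At most $Q$ points appear in all, so $\int H\,d\gamma\le Q/(N-1)$ by symmetry. Now (3.11) gives
$$\int_GH\,d\gamma\le Q\Big(\frac{\kappa Q}{N-1}+2e^{-2k}\Big).$$
Summing over $j$, the probability that some $x_j\in G$ with $j\ge2$ appears is at most $\kappa Q^2+2Qe^{-k}$. This is at most $0.01$ for small $c$.

The probability that the algorithm outputs an $x_j$ which has not appeared is zero. Indeed, the output of the run without $x_j$ is independent of $x_j$, and $\gamma$ has no atoms.

*The point $x_1$.* Consider the reference law under which $y\sim N(0,(1+\rho^2)I)$ is independent of $X$ and of all the points. Under this law, symmetry and the preceding observation show that $x_1$ is output with probability at most $Q/N$. The true law has a likelihood ratio with second moment $(1+\rho^2)^n\le e^{k/4}$. By Cauchy–Schwarz, the true probability is at most $(e^{k/4}Q/N)^{1/2}\le0.01$.

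Adding these probabilities proves the claim, and the theorem follows. $\square$

## 4. Discussion.

### 4.1. *Significance for reconstruction with learned priors.*

The analysis in [13] obtains recovery from posterior sampling. Our results show that the two tasks have different computational thresholds. For $n$ a large multiple of $k$, the priors of Theorem 1.4 require exponentially many calls for posterior sampling, while Theorem 1.2 applies to them with polynomially many.

Several limitations should be stated. The proofs use the Gaussian law of the design in an essential way, and do not cover partial Fourier measurements. We have not optimized the constants, or the powers of $\lambda$ and $\delta$ in (1.8), and we report no experiments. Finally, Theorem 1.4 concerns black-box algorithms. An explicit prior may be easier: for the Gaussian spike-and-slab prior, the number of measurements in [15] grows only as the power $3/2$ of the sparsity, up to logarithmic factors.

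### 4.2. *Connections with other work.*

The use of correlated residuals, with direct observation as the benchmark, comes from [7]. Approximate message passing also exploits the fact that a corrected residual resembles Gaussian noise, and it links denoising risk to measurement counts [9, 18]. The rigorous theory for general denoisers in [2] is asymptotic and assumes Lipschitz continuity. Within its scope it gives sharp constants and reuses all measurements at every step. Theorem 1.1 uses the standard device of sample splitting and gives up both features. In return it is nonasymptotic, holds in total variation and allows any denoiser.

Projected gradient methods [3, 20] recover signals from a low-complexity set, given a projection onto that set which is accurate at the iterates. Condition (1.3) does not supply such a projection. Other efficient results assume a network with random weights [12], conditions on tilts of the prior and on the conditioning of the measurements [6], or global or local log-concavity [22]. The recent work of Lee, Xu and Chi [16] treats diffusion priors for sparse recovery. Theorem 1.2 assumes only the covering bound of [13] and a bound on the norm.

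Transforming one statistical model into another is a familiar tool in average-case reductions [5], and signed kernels are used for that purpose in [17]. Lemma 3.1 is in this spirit, although we have not seen its harmonic kernel elsewhere. Identity (3.2) is a Hellinger affinity argument of the kind used in posterior concentration [23]. Approximating a regression posterior by a direct-observation posterior, recentered at a preliminary estimate, appears for spike-and-slab priors in [14]. Theorem 1.4 complements [11], which gives a cryptographic lower bound for a specially chosen measurement matrix.

## APPENDIX

This appendix derives (1.4) from (1.3). The argument is a conditional form of known analyses of diffusion models [1, 8].

**Lemma A.1.** *Let $\nu$ have bounded support, let $\varsigma>0$, and put $H=\log(1+1/(t\varsigma^2))$. Suppose that (1.3) holds, with $0<\varepsilon_0\le1$, at all precisions between $t$ and $t+\varsigma^{-2}$. Then $N=\lceil2pH/\varepsilon_0^2\rceil$ evaluations of $\hat D$ give a sampler at precision $t$ with blur $\varsigma$ and error $\varepsilon_0\sqrt{1+H}$.*

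*Proof.* Put $\alpha=e^{H/N}-1$ and $s_i=(1+\alpha)^it$. Then $s_N=t+\varsigma^{-2}$, $\alpha\le\varepsilon_0^2/p$ and $\alpha N\le2H$. Starting from $W_0=tw$, iterate
$$W_{i+1}=W_i+\alpha s_i\,\hat D(W_i/s_i,s_i)+\sqrt{\alpha s_i}\,g_i,$$
and return $\varsigma^2(W_N-W_0)$.

Compare this with the process in which $\hat D$ is replaced by $\beta$. In that process $W_i/s_i$ is a direct observation of precision $s_i$, and is sufficient for $\beta$ given the past. Its output is $\beta+\varsigma g$, with $g$ independent of $(\beta,w)$, and so has the desired conditional law.

At step $i$, the mean relative entropy of the exact transition with respect to the approximate one is
$$\frac{\alpha s_i}2\,\mathbf E\|\beta-\hat D\|^2-\big(I(s_{i+1})-I(s_i)\big)\le\frac{\alpha s_i}2\big(M(s_i)-M(s_{i+1})\big)+\frac{\alpha\varepsilon_0^2}2,$$
by (2.1) and (1.3). Since $M(s)\le p/s$, summation by parts gives
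$$\sum_is_i\big(M(s_i)-M(s_{i+1})\big)\le p(1+H).$$
The total relative entropy is therefore at most $\frac32(1+H)\varepsilon_0^2$. Pinsker's inequality completes the proof. $\square$
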